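\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\usepackage{microtype}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand*{\C}{\mathbb C}
\newcommand*{\N}{\mathbb N}
\newcommand*{\Bound}{\mathbb B}
\newcommand*{\T}{\mathcal T}
\newcommand*{\M}{\mathcal M}
\newcommand*{\nn}{\mathbf n}
\newcommand*{\red}{\mathrm r}
\newcommand*{\op}{\mathrm{op}}
\newcommand*{\cb}{\mathrm{cb}}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\newcommand*{\cstar}{\texorpdfstring{$C^*$\nobreakdash-\hspace{0pt}}{C*-}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

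\begin{document}
\title{Finite-dimensional subspaces of groupoid $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a simple, separable, unital \cstar{}algebra that is not completely
isomorphic, as an operator space, to the reduced \cstar{}algebra of any twisted \'etale
groupoid. The obstruction lies in its finite-dimensional subspaces, so it survives Morita
equivalence, mutual embedding and tensoring with any nonzero exact \cstar{}algebra. We
also prove that the algebra cannot be approximated locally by subalgebras with such
models. It can be chosen isomorphic to its opposite.
\end{abstract}
\maketitle

\section{Introduction}

A groupoid model turns questions about a \cstar{}algebra into questions about dynamics, so
one wants to know how far such models reach. Every separable \cstar{}algebra with a Cartan
subalgebra is the reduced algebra $C^*_\red(G,\Sigma)$ of a twisted \'etale
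groupoid~\cite{Renault}, and this covers all classifiable simple
\cstar{}algebras~\cite{Li}. When an algebra has no model, one may still hope to obtain one
by stabilising it, by tensoring it with $\mathcal O_2$, or by passing to the building
blocks of an inductive limit.

We prove that there are separable \cstar{}algebras for which all of these remedies fail,
even if one is prepared to forget the multiplication. Call two \cstar{}algebras
\emph{locally equivalent} if there is a constant $\mu$ such that each finite-dimensional
subspace of either one is $\mu$-completely isomorphic to a subspace of a matrix algebra
over the other. This relation is very coarse. It is implied by complete isomorphism, by
Morita equivalence and by mutual embeddability, and it identifies $D$ with $D\otimes E$
for every nonzero exact~$E$. We construct a simple, separable, unital \cstar{}algebra $D$
that is not locally equivalent to $C^*_\red(G,\Sigma)$ for any twisted \'etale groupoid,
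Hausdorff or not. Moreover, none of the algebras $D\otimes E$ is the closure of an
increasing union of such groupoid algebras.

The first obstruction to groupoid models is due to Buss and Sims~\cite{Buss-Sims}:
untwisted groupoid algebras are self-opposite, while some continuous-trace algebras are
not. Moradi~\cite{Moradi} recently found a simple, separable, nuclear algebra that is not
self-opposite. These examples have twisted models, at least after stabilisation. Buss,
Garcia and Pacheco~\cite{BGP1,BGP2} showed that $\Bound(\ell^2)$, and indeed every von
Neumann algebra that is not subhomogeneous, has no reduced twisted Hausdorff model. They
ask for a separable example in the last of the open questions in~\cite{BGP1}, and $D$ is
one. In the measurable setting, Donvil and Vaes~\cite{Donvil-Vaes} constructed
II$_1$~factors that do not come from twisted discrete groupoids. All of these results
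concern maps that preserve products.

Our example is built from an algebra $A$ generated by direct sums of Gaussian random
matrices $S_{i,n}$ of rapidly growing size. Algebras of this kind are studied by Haagerup
and Thorbj\o rnsen~\cite{HT} and by Pisier~\cite{Pisier:subexp}. They are not exact,
because the maximally entangled vector makes $\sum_i S_{i,n}\otimes\overline{S_{i,n}}$
large; the use of such tensors to tell operator spaces apart goes back to Junge and
Pisier~\cite{Junge-Pisier}. We show in Section~\ref{sec:random} that in any tensor product
of copies of $A$ and $A^\op$, a sum $\sum_i c_i\otimes\overline{S_{i,n}}$ can only be
large on account of maximal entanglement with a \emph{single} factor. A groupoid algebra,
on the other hand, can be spread over three tensor factors by copying the basis of its
regular representation, and this destroys the entanglement with each single factor. In
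quantum information theory the incompatibility is known as monogamy of entanglement.

The three factors come from the map $v\mapsto v\otimes\overline v\otimes v$, which is used
for twisted group von Neumann algebras in~\cite{Donvil-Vaes}. The random matrix estimate
is related to strong convergence for independent matrices in different tensor
legs~\cite{BC,CGV}, and as in~\cite{CGV} we use exactness to take limits one at a time. We
need the same matrices to appear in several legs, so we give a direct proof on Fock space.
Fock space operators are used to bound moments of random matrices in~\cite{BKNPW}, and
approximate Cuntz relations for matrices of creation operators appear
in~\cite{Shlyakhtenko}.

\section{Random matrix \cstar{}algebras and their tensor powers}
\label{sec:random}

Here we construct the algebra $A$ and prove the estimate on which everything else rests.
We begin with some notation.

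Tensor products of \cstar{}algebras are minimal, and $\tr$ is the normalised trace on
$M_d$. For an operator $a$ on $\ell^2(I)$, let $\overline a$ be its entrywise conjugate,
and put $a^+\defeq a$ and $a^-\defeq\overline a$. We use the same notation for sets of
operators. If $B\subseteq\Bound(\ell^2(I))$ is a \cstar{}algebra, then transposition
identifies $B^\op$ with~$\overline B$. We use freely that nuclearity passes to quotients,
extensions, tensor products and Morita equivalent algebras; see~\cite{Brown-Ozawa} for
background.

For each $d\ge1$, let $X_1^{(d)},X_2^{(d)},\dots$ be independent GUE matrices of size~$d$.
So they are self-adjoint centred Gaussian matrices, and the rescaled entries
$\sqrt d\,X^{(d)}_{i,\alpha\beta}$ form an orthonormal family in $L^2$.

Fix signs $\varepsilon=(\varepsilon_0,\dots,\varepsilon_r)$. We call the factors of
$(\C^d)^{\otimes(r+1)}$, and their indices $0,\dots,r$, \emph{legs}. Let
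$e^j_{\alpha\beta}$ act in leg $j$ as the matrix unit $e_{\alpha\beta}$ if
$\varepsilon_j=+$, and as $e_{\beta\alpha}$ if $\varepsilon_j=-$. For $i\ge1$ and
$j\neq l$, put
\[
x_i^j(d)\defeq\sum_{\alpha,\beta}X^{(d)}_{i,\alpha\beta}\,e^j_{\alpha\beta}
\quad\text{and}\quad
p^{jl}(d)\defeq\frac1d\sum_{\alpha,\beta}e^j_{\beta\alpha}e^l_{\alpha\beta}.
\]
Thus $x_i^j(d)$ is $(X_i^{(d)})^{\varepsilon_j}$ acting in leg~$j$. If
$\varepsilon_j=\varepsilon_l$, then $p^{jl}(d)$ is $1/d$ times the flip of legs $j$
and~$l$. Otherwise it is the projection onto the maximally entangled vector
$d^{-1/2}\sum_\alpha e_\alpha\otimes e_\alpha$ in these two legs.

\begin{lemma}\label{lem:Fock}
For each $\varepsilon$ there is a unital \cstar{}algebra $\T$, generated by elements
$L_i^j$ for $i\ge1$ and $0\le j\le r$, with the following properties.
\begin{enumerate}
\item There are projections $p^{jl}=p^{lj}$ in $\T$ such that, for $j\ne l$,
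\[
(L_i^j)^*L_h^j=\delta_{ih}1,\qquad [L_i^j,L_h^l]=0,\qquad
[(L_i^j)^*,L_h^l]=\delta_{ih}\,p^{jl}.
\]
\item For each set $J$ of legs, $\T_J\defeq C^*(1,L_i^j: i\ge1,\ j\in J)$ is nuclear.
\item Put $x_i^j\defeq L_i^j+(L_i^j)^*$. Almost surely, every noncommutative polynomial
$y$ in the $x_i^j$ and $p^{jl}$ satisfies $\limsup_d\|y(d)\|\le\|y\|_\T$, where $y(d)$ is
its value at the matrices $x_i^j(d)$ and $p^{jl}(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $d$. The Wiener--It\^o isomorphism \cite[Chapters 4 and~13]{Janson} identifies the
$L^2$-space of the $X_i^{(d)}$ with the symmetric Fock space over
$\ell^2(\N)\otimes\C^d\otimes\C^d$. The constant function $1$ becomes the vacuum $\Omega$,
and multiplication by $\sqrt d\,X^{(d)}_{i,\alpha\beta}$ becomes
$a^*_{i,\alpha\beta}+a_{i,\beta\alpha}$, where the $a_{i,\alpha\beta}$ are the
annihilation operators of the standard basis. On the tensor product of
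$(\C^d)^{\otimes(r+1)}$ with the finite-particle vectors, define
\[
L_i^j\defeq d^{-1/2}\sum_{\alpha,\beta}e^j_{\alpha\beta}\otimes a^*_{i,\alpha\beta}.
\]
Then $L_i^j+(L_i^j)^*$ is multiplication by $x_i^j(d)$. By the canonical commutation
relations, the second and third identities in~(1) hold exactly, with $p^{jl}(d)$ in place
of $p^{jl}$.

Let $Q_m$ be the projection onto the vectors with at most $m$ particles. If
$\varepsilon_j=+$, then
\[
(L_i^j)^*L_h^j=\delta_{ih}1+\frac1d\sum_{\alpha,\beta,\gamma}
e^j_{\beta\gamma}\otimes a^*_{h,\alpha\gamma}a_{i,\alpha\beta}.
\]
On the $m$-particle space, the last sum is the restriction of a sum of $m$ contractions,
one for each particle. Each applies $e_{hi}$ to the first tensor factor of its particle
and flips the third factor with leg~$j$. If $\varepsilon_j=-$, the same holds with the
second factor instead of the third. Hence
\begin{equation}\label{eq:Cuntz}
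\bigl\|\bigl((L_i^j)^*L_h^j-\delta_{ih}1\bigr)Q_m\bigr\|\le m/d.
\end{equation}
Now suppose that $\varepsilon_j\ne\varepsilon_l$, and write $p=p^{jl}(d)$. We have
$pbp=\tr(b)p$ for every matrix $b$ acting in leg~$j$. So
$pL_i^j(L_i^j)^*p=d^{-2}p\otimes\sum_{\alpha,\beta}a^*_{i,\alpha\beta}a_{i,\alpha\beta}$,
and therefore
\begin{equation}\label{eq:pL}
\|p^{jl}(d)L_i^jQ_m\|^2\le(m+1)/d^2.
\end{equation}
Also, $\|p^{jl}(d)p^{jl'}(d)\|\le1/d$ whenever $j,l,l'$ are distinct. This is clear if
either factor is a multiple of a flip, and otherwise it follows from
$p\,p^{jl'}(d)\,p=d^{-2}p$.

An element $w$ of the free unital $^*$-algebra on symbols $L_i^j$ defines an operator
$w_d$ for each~$d$. Put
\[
\|w\|\defeq\sup_{q\in\N}\,\limsup_{d\to\infty}\|w_dQ_{\lfloor\sqrt d\rfloor+q}\|.
\]
Since $w_d$ changes the particle number by at most the degree of $w$, this is
submultiplicative and invariant under the involution. It satisfies $\|w\|^2\le\|w^*w\|$,
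and it is finite by~\eqref{eq:Cuntz}. So it is a \cstar{}seminorm. Let $\T$ be the
Hausdorff completion, and put $p^{jl}\defeq[(L_1^j)^*,L_1^l]$; this is zero if
$\varepsilon_j=\varepsilon_l$. The computations above give~(1). They also give, for
distinct legs $j,l,l'$,
\begin{equation}\label{eq:relations}
p^{jl}L_i^j=0,\qquad p^{jl}p^{jl'}=0,\qquad [p^{jl},L_i^{l'}]=0.
\end{equation}
In particular, the projections $p^{jl}$ commute with each other.

We prove~(2) by induction on $|J|$, starting from $\T_\emptyset=\C$. Consider the elements
$uqv^*$, where $u$ and $v$ are products of the $L_i^j$ and $q$ is a product of the
$p^{jl}$, with all legs in $J$ and empty products allowed. By~\eqref{eq:relations},
$p^{jl}u$ is zero if $u$ has a factor from leg $j$ or $l$, and is $up^{jl}$ otherwise.
Likewise, $(L_i^j)^*q$ is zero if a factor of $q$ involves leg $j$, and is $q(L_i^j)^*$
otherwise. Using these rules and~(1) to move $(L_i^j)^*$ to the right, we see that the span
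of the $uqv^*$ is invariant under left multiplication by the generators of $\T_J$ and
their adjoints. So it is dense in~$\T_J$.

Let $p=p^{jl}$ with $j,l\in J$, and let $J'=J\setminus\{j,l\}$. The same rules show that
$p\,uqv^*p\in p\T_{J'}$. As $p$ commutes with $\T_{J'}$, the corner $p\T_Jp=p\T_{J'}$ is a
quotient of $\T_{J'}$. Hence this corner is nuclear, and so is the ideal of $\T_J$
generated by~$p$. The sum of these finitely many ideals is nuclear. By~(1), the quotient
of $\T_J$ by this sum is generated by commuting homomorphic images of $\mathcal O_\infty$,
so it is nuclear too. This proves~(2).

For~(3), let $g\ge1$ bound the degree of $y$ in the $L_i^j$ and their adjoints, and put
$q=\lfloor\sqrt d/(2g)\rfloor$. Summing over an orthonormal basis of
$(\C^d)^{\otimes(r+1)}$, we get
\[
\mathbb E\Tr\bigl((y(d)^*y(d))^q\bigr)
=\sum_e\bigl\langle(y_d^*y_d)^q(e\otimes\Omega),e\otimes\Omega\bigr\rangle
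\le d^{r+1}\|y_d^*y_dQ_{\lfloor\sqrt d\rfloor}\|^q,
\]
because each of the $q$ factors acts on a vector with at most $\sqrt d$ particles. If
$t>t'>\|y\|_\T$, it follows that $\mathbb P(\|y(d)\|>t)\le d^{r+1}(t'/t)^{2q}$ for
large~$d$. This is summable in~$d$. The Borel--Cantelli lemma gives~(3) for the countably
many polynomials with Gaussian rational coefficients, and the general case follows by
approximating coefficients.
\end{proof}

From now on we fix one outcome of the random matrices such that
Lemma~\ref{lem:Fock}(3) holds for every $\varepsilon$, and such that
$\tr((X_i^{(d)})^2)\to1$ for every~$i$. The latter holds almost surely because this trace
has mean $1$ and variance $2/d^2$.

The bound in Lemma~\ref{lem:Fock}(3) allows nuclear coefficients. Indeed, it gives a
$^*$-homomorphism from $C^*(1,x_i^j,p^{jl}:j,l\in J)\subseteq\T_J$ to
$\prod_dM_d^{\otimes J}/\bigoplus_dM_d^{\otimes J}$. Tensoring with a nuclear
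\cstar{}algebra $E$ commutes with this quotient. So every polynomial $y$ in these
variables with coefficients in $E$ satisfies
\begin{equation}\label{eq:coefficients}
\limsup_d\|y(d)\|_{E\otimes M_d^{\otimes J}}\le\|y\|_{E\otimes\T_J}.
\end{equation}

We shall choose sizes $d_1<d_2<\cdots$ and put $S_{i,n}\defeq X_i^{(d_n)}$ for $i\le n$
and $S_{i,n}\defeq0$ for $i>n$. To make the choice, we must let different legs carry
different sizes. Let $y$ be a polynomial in variables $x_i^j$ and $p^{jl}$ with
coefficients in $M_N$. Given $\nn=(n_0,\dots,n_r)$, write $J_n\defeq\{j:n_j=n\}$. For
$m\ge1$, define
\[
y(\nn;m)\in M_N\otimes\bigotimes_{n<m}M_{d_n}^{\otimes J_n}\otimes
\bigotimes_{n\ge m}\T_{J_n}
\]
by the following substitutions. If $n_j\ne n_l$, then $p^{jl}$ is replaced by~$0$. If
$j,l\in J_n$ and $n<m$, then $x_i^j$ is replaced by $S_{i,n}^{\varepsilon_j}$ acting in
leg $j$, and $p^{jl}$ by $p^{jl}(d_n)$. If $j,l\in J_n$ and $n\ge m$, we use the elements
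$x_i^j$ and $p^{jl}$ of the factor $\T_{J_n}$. For $m>\max_jn_j$ the result is a matrix
that does not depend on $m$, and we call it $y(\nn)$.

Enumerate the triples $(N,\varepsilon,y)$ in which the coefficients of $y$ have Gaussian
rational entries. Given $d_1,\dots,d_{m-1}$, choose a larger $d_m$ such that
$\|X_i^{(d_m)}\|\le3$ for $i\le m$, and such that
\begin{equation}\label{eq:step}
\|y(\nn;m+1)\|\le\|y(\nn;m)\|+2^{-m}
\end{equation}
for all $\nn$ and for those of the first $m$ triples that only involve variables $x_i^j$
with $i\le m$. This is possible. The first condition holds for large $d_m$ because
$\|x_i^j\|_\T\le2$. The two norms in~\eqref{eq:step} depend on $\nn$ only through
$J_1,\dots,J_m$ and the partition of the remaining legs, so there are finitely many
inequalities to arrange. Each holds for large $d_m$ by~\eqref{eq:coefficients}, with
$J=J_m$ and with $E$ the tensor product of all the other factors, which is nuclear by
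Lemma~\ref{lem:Fock}(2). Summing~\eqref{eq:step} over $m\ge n_0$, we find that for each
triple in our list and all sufficiently large~$n_0$,
\begin{equation}\label{eq:sum}
\|y(\nn)\|\le\|y(\nn;n_0)\|+2^{1-n_0}\quad\text{for all }n_1,\dots,n_r.
\end{equation}

We can now define our algebra. Let
\[
\M\defeq\prod_nM_{d_n},\qquad s_i\defeq(S_{i,n})_n\in\M,\qquad
A\defeq C^*(1,s_1,s_2,\dots)\subseteq\M.
\]
Then $\|s_i\|\le3$. Evaluating $\sum_iS_{i,n}\otimes\overline{S_{i,n}}$ in the maximally
entangled state gives
\begin{equation}\label{eq:lower}
\liminf_n\Bigl\|\sum_{i=1}^ks_i\otimes\overline{S_{i,n}}\Bigr\|
\ge\lim_n\sum_{i=1}^k\tr(S_{i,n}^2)=k.
\end{equation}

A \emph{tensor word} is a \cstar{}algebra of the form
$C=M_N\otimes A^{\varepsilon_1}\otimes\dots\otimes A^{\varepsilon_r}$ with $N\ge1$ and
$r\ge0$. It is contained in $\widehat C\defeq M_N\otimes\M^{\otimes r}$. Let
$\iota_n^j\colon M_{d_n}\to\widehat C$ be the inclusion of the $n$th block in the $j$th
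copy of $\M$, and consider the projection
\[
P_n^j\defeq\frac1{d_n}\sum_{\alpha,\beta}\iota_n^j(e_{\alpha\beta})\otimes e_{\alpha\beta}
\in\widehat C\otimes M_{d_n}.
\]

\begin{theorem}\label{thm:words}
Let $c_1,\dots,c_k$ be contractions in a tensor word
$C=M_N\otimes A^{\varepsilon_1}\otimes\dots\otimes A^{\varepsilon_r}$, and let $\eta>0$.
There are finitely many elementary tensors $u_t,v_t\in C$ and indices $j_t$ with
$\varepsilon_{j_t}=+$, all independent of $n$, such that
\[
\limsup_n\Bigl\|\sum_{i=1}^kc_i\otimes\overline{S_{i,n}}
-\sum_t(u_t\otimes1)P_n^{j_t}(v_t\otimes1)\Bigr\|\le2\sqrt k+\eta.
\]
\end{theorem}

\begin{proof}
Let $U$ be the universal unital \cstar{}algebra generated by self-adjoint elements $x_i^j$
of norm at most $3$, for $i\ge1$ and $1\le j\le r$, such that elements with different $j$
commute. Sending $x_i^j$ to $s_i^{\varepsilon_j}$ in the $j$th factor maps $M_N\otimes U$
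onto~$C$. So there are polynomials $f_1,\dots,f_k$ in the $x_i^j$, with Gaussian rational
matrix coefficients, that are contractions in $M_N\otimes U$ and whose images $c_i'\in C$
satisfy $\|c_i-c_i'\|\le\eta/(3k)$. Replacing each $c_i$ by $c_i'$ changes
$\sum_ic_i\otimes\overline{S_{i,n}}$ by at most~$\eta$.

Add a leg $0$ with $\varepsilon_0=-$. Let $\partial_i$ be the derivation on noncommutative
polynomials that vanishes on $M_N$ and has $\partial_ix_h^j=\delta_{ih}p^{j0}$. Put
\[
y\defeq\sum_{i=1}^k\bigl(f_ix_i^0-\partial_if_i\bigr).
\]
Fix $\nn$ and make the substitution that defines $y(\nn;n_0)$. Leg $0$ then belongs to the
factor $\T_{J_{n_0}}$, so the isometries $L_i^0$ are available. We have
$[x_h^j,L_i^0]=\delta_{ih}p^{j0}$ for all $j\ge1$: this follows from
Lemma~\ref{lem:Fock}(1) if $n_j=n_0$, and otherwise both sides vanish. Hence
$\partial_if_i=[f_i,L_i^0]$, and so
\[
y(\nn;n_0)=\sum_{i=1}^kL_i^0f_i+\sum_{i=1}^kf_i(L_i^0)^*.
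\]
The substituted elements $x_i^j$ satisfy the relations of $U$, again by
Lemma~\ref{lem:Fock}(1). So the $f_i$ are contractions. Since the $L_i^0$ have orthogonal
ranges, each of the two sums has norm at most $\sqrt k$. Now~\eqref{eq:sum} gives
\[
\limsup_{n\to\infty}\ \sup_{n_1,\dots,n_r}\|y(n,n_1,\dots,n_r)\|\le2\sqrt k.
\]

By the Leibniz rule, $\sum_i\partial_if_i$ is a finite sum of terms $u_tp^{j_t0}v_t$,
where $u_t$ and $v_t$ are monomials with matrix coefficients. Their images in $C$, which
we denote by the same letters, are elementary tensors. As $n_1,\dots,n_r$ vary, the
matrices $y(n,n_1,\dots,n_r)$ are the blocks of the element
\[
\sum_ic_i'\otimes\overline{S_{i,n}}-\sum_t(u_t\otimes1)R_n^{j_t}(v_t\otimes1)
\]
of $\widehat C\otimes M_{d_n}$. Here $R_n^j=P_n^j$ if $\varepsilon_j=+$, and
$\|R_n^j\|=1/d_n$ if $\varepsilon_j=-$. The norm of this element is the supremum of the
norms of its blocks. The terms with $\varepsilon_{j_t}=-$ tend to zero, and discarding
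them completes the proof.
\end{proof}

\section{Groupoid \cstar{}algebras and their subspaces}
\label{sec:groupoids}

We now compare $A$ with groupoid algebras. We first recall the one feature of those
algebras that we need, and some facts about operator spaces.

Let $G$ be an \'etale groupoid with locally compact Hausdorff unit space. We do not assume
that $G$ is Hausdorff or second countable. Let $\Sigma$ be a twist over $G$, with Fell
line bundle~$\mathcal L$. Then $C^*_\red(G,\Sigma)$ is generated by the compactly
supported continuous sections of $\mathcal L$ on open bisections, and it acts faithfully
by left convolution on $\bigoplus_{g\in G}\mathcal L_g$. Choose a unit vector in each
$\mathcal L_g$. A section on a bisection then acts on $\ell^2(G)$ as a \emph{weighted
partial permutation}, that is, by a matrix with at most one nonzero entry in each row and
each column.

We call a \cstar{}algebra \emph{monomial} if it is isomorphic to one generated by weighted
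partial permutations on some $\ell^2(I)$. So every $C^*_\red(G,\Sigma)$ is monomial. So
are uniform Roe algebras, reduced \cstar{}algebras of left cancellative semigroups, and
algebras generated by quasi-regular representations of discrete groups. Matrix algebras
over monomial algebras are monomial.

Two operator spaces are \emph{$\mu$-completely isomorphic} if there is a linear bijection
$T$ between them with $\|T\|_\cb\|T^{-1}\|_\cb\le\mu$. We use three standard results
from~\cite{Pisier:book}. First, a completely bounded map from a subspace of a unital
\cstar{}algebra into $\Bound(H)$ has the form $c\mapsto V^*\pi(c)W$, where $\pi$ is a
unital representation of that \cstar{}algebra and $\|V\|^2$ and $\|W\|^2$ are at most the
completely bounded norm (Theorem~1.6). Second, a sufficiently small perturbation of a
basis of a finite-dimensional operator space spans an almost completely isometric space
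(Lemma~2.13.2). Third, finite-dimensional subspaces of exact \cstar{}algebras embed almost
completely isometrically in matrix algebras (Corollary~17.5).

The last two results show that $B$ and $B\otimes E$ are locally equivalent, in the sense
of the introduction, when $E$ is nonzero and exact. Morita equivalent algebras $B$ and $D$
are also locally equivalent. Indeed, $B$ has a contractive approximate identity of
elements $e=\sum_{\alpha=1}^N{}_B\langle\xi_\alpha,\xi_\alpha\rangle$ with $\xi_\alpha$ in
an imprimitivity bimodule. The map $b\mapsto ebe$ is the composite of the complete
contraction $b\mapsto(\langle\xi_\alpha,b\xi_\beta\rangle_D)_{\alpha,\beta}$ into $M_N(D)$
with a complete contraction back into~$B$. So on a given finite-dimensional subspace, the
first of these maps is eventually almost completely isometric.

Say that a \cstar{}algebra $B$ is \emph{$\lambda$-subordinate} if, for every
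$\mu>\lambda$, each finite-dimensional subspace of $B$ is $\mu$-completely isomorphic to a
subspace of some tensor word. Say that $B$ is \emph{subordinate} if this holds for some
$\lambda\ge1$. By perturbation, it is enough to consider subspaces of a dense linear
subspace of~$B$. So the class of $1$-subordinate algebras contains $A$ and all exact
algebras, and is closed under subalgebras, opposites, tensor products and closures of
increasing unions. Matrix algebras over a $\lambda$-subordinate algebra are
$\lambda$-subordinate, and an algebra that is locally equivalent to a subordinate one is
subordinate.

The following estimate should be compared with~\eqref{eq:lower}.

\begin{theorem}\label{thm:main}
Let $B$ be a monomial \cstar{}algebra, for example the reduced \cstar{}algebra of a
twisted \'etale groupoid. If $B$ is $\lambda$-subordinate, then all contractions
$b_1,\dots,b_k\in B$ satisfy
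\[
\limsup_n\Bigl\|\sum_{i=1}^kb_i\otimes\overline{S_{i,n}}\Bigr\|\le2\lambda^3\sqrt k.
\]
\end{theorem}

\begin{proof}
Let $B$ be generated by a self-adjoint set of weighted partial permutations on
$H=\ell^2(I)$. Define an isometry $\Delta\colon H\to H\otimes H\otimes H$ by
$\Delta\delta_x=\delta_x\otimes\delta_x\otimes\delta_x$. If $w$ is one of the generators
and $w\delta_x=\theta\delta_{x'}$, then $ww^*w\delta_x=|\theta|^2\theta\delta_{x'}$. Hence
\[
(w\otimes\overline w\otimes w)\Delta=\Delta\,ww^*w.
\]
So the range of $\Delta$ reduces the \cstar{}subalgebra of
$B\otimes\overline B\otimes B$ generated by the elements $w\otimes\overline w\otimes w$,
and $z\mapsto\Delta^*z\Delta$ is a $^*$-homomorphism from this subalgebra into~$B$. Its
image contains $ww^*w$, hence $(w^*w)^3$, hence $w^*w$, and hence
$w=\lim_{t\downarrow0}ww^*w(w^*w+t)^{-1}$. So it is surjective, and contractions in $B$
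lift to contractions.

Fix $\eta>0$ and $\mu>\lambda$. By the preceding paragraph, there are a finite-dimensional
subspace $F\subseteq B$ and contractions $z_i\in F\otimes\overline F\otimes F$ with
$\|\Delta^*z_i\Delta-b_i\|\le\eta/(3k)$. Choose a tensor word $C$ and a complete
contraction $T\colon F\to C$ with $\|T^{-1}\|_\cb\le\mu$ on $T(F)$. Factorising $T^{-1}$
gives a unital representation $\pi$ of $\widehat C$ on some $K=\ell^2(I')$, and operators
$V,W\colon H\to K$ of norm at most $\sqrt\mu$, such that
\[
f=V^*\pi(Tf)W\quad\text{for all }f\in F.
\]
Put $\overline T(\overline f)\defeq\overline{Tf}$ and
$\overline\pi(\overline c)\defeq\overline{\pi(c)}$. The algebra
$C'\defeq C\otimes\overline C\otimes C$ is a tensor word with
$\widehat{C'}=\widehat C^{\,\otimes3}$, and the elements
$c_i\defeq(T\otimes\overline T\otimes T)(z_i)$ are contractions in~$C'$. Let
$\pi'\defeq\pi\otimes\overline\pi\otimes\pi$, and define
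$\Phi\colon\widehat{C'}\to\Bound(H)$ by
\[
\Phi(c)\defeq\Delta^*(V\otimes\overline V\otimes V)^*\,\pi'(c)\,
(W\otimes\overline W\otimes W)\Delta.
\]
Then $\|\Phi\|_\cb\le\mu^3$ and $\Phi(c_i)=\Delta^*z_i\Delta$.

We claim that for all $u,v\in C'$ and every $j$,
\begin{equation}\label{eq:monogamy}
\lim_n\bigl\|(\Phi\otimes\mathrm{id})\bigl((u\otimes1)P_n^j(v\otimes1)\bigr)\bigr\|=0.
\end{equation}
Granting this, apply $\Phi\otimes\mathrm{id}$ to the expression in
Theorem~\ref{thm:words}. We obtain
\[
\limsup_n\Bigl\|\sum_ib_i\otimes\overline{S_{i,n}}\Bigr\|\le\mu^3(2\sqrt k+\eta)+\eta,
\]
and the theorem follows on letting $\eta\to0$ and $\mu\to\lambda$.

To prove~\eqref{eq:monogamy}, we may assume by linearity and continuity that
$v=v_1\otimes v_2\otimes v_3$ in $C\otimes\overline C\otimes C$. Then
$\pi'(v)(W\otimes\overline W\otimes W)=W_1\otimes W_2\otimes W_3$ for operators
$W_1,W_2,W_3\colon H\to K$ that do not depend on~$n$. Write $d=d_n$ and
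$P=(\pi'\otimes\mathrm{id})(P_n^j)$. It suffices to show that
\begin{equation}\label{eq:overlap}
\bigl\|P\bigl((W_1\otimes W_2\otimes W_3)\Delta\otimes1\bigr)\bigr\|
\le d^{-1/2}\|W_1\|\|W_2\|\|W_3\|.
\end{equation}
The projection $P$ acts on $\C^d$ and on just one of the three copies of~$K$. We treat the
first copy; the other two cases are the same. On $K\otimes\C^d$ it is
$P_0=d^{-1}\sum_{\alpha,\beta}\sigma(e_{\alpha\beta})\otimes e_{\alpha\beta}$, where
$\sigma$ is a possibly degenerate representation of~$M_d$. For $\zeta\in K$ and
$\xi\in\C^d$, the matrix
$\rho=\sum_{\alpha,\beta}\overline{\xi_\alpha}\xi_\beta e_{\alpha\beta}$ has norm
$\|\xi\|^2$, so
\[
\|P_0(\zeta\otimes\xi)\|^2=d^{-1}\langle\sigma(\rho)\zeta,\zeta\rangle
\le d^{-1}\|\zeta\|^2\|\xi\|^2.
\]
Let $\omega=\sum_x\delta_x\otimes\omega_x\in H\otimes\C^d$. We may apply $W_2$ and $W_3$
after $P_0$, since they act on other tensor factors. Before they are applied, the terms
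for different $x$ are orthogonal, because they carry the vectors
$\delta_x\otimes\delta_x$ in the second and third factors. Therefore
\begin{align*}
\bigl\|P\bigl((W_1\otimes W_2\otimes W_3)\Delta\otimes1\bigr)\omega\bigr\|^2
&\le\|W_2\|^2\|W_3\|^2\sum_x\|P_0(W_1\delta_x\otimes\omega_x)\|^2\\
&\le d^{-1}\|W_1\|^2\|W_2\|^2\|W_3\|^2\|\omega\|^2.
\end{align*}
This is~\eqref{eq:overlap}.
\end{proof}

\begin{corollary}\label{cor:local}
Let $D$ be a subordinate \cstar{}algebra that contains a completely isometric copy of~$A$.
\begin{enumerate}
\item No monomial \cstar{}algebra is locally equivalent to~$D$.
\item There is a finite subset of $D$ that does not lie within distance less than $1/6$ of
any one monomial \cstar{}subalgebra of~$D$.
\end{enumerate}
\end{corollary}

\begin{proof}
We regard the $s_i$ as elements of $D$; then~\eqref{eq:lower} still holds.

(1) Suppose that $B$ is monomial and locally equivalent to $D$ with constant~$\mu$. Then
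$B$ is $\lambda$-subordinate for some~$\lambda$. For each $k$ there is a complete
contraction $T$ from the span of $s_1,\dots,s_k$ into some $M_N(B)$ with
$\|T^{-1}\|_\cb\le\mu$. Apply Theorem~\ref{thm:main} to $M_N(B)$ and the contractions
$T(s_i)/3$. With~\eqref{eq:lower} this gives $k/(3\mu)\le2\lambda^3\sqrt k$, which is
false for large~$k$.

(2) Let $D$ be $\lambda$-subordinate, and suppose that a monomial subalgebra contains
$b_1,\dots,b_k$ with $\|b_i-s_i\|<1/6$. Then $\|b_i\|\le4$ and
$\|\sum_i(b_i-s_i)\otimes\overline{S_{i,n}}\|\le k/2$. So~\eqref{eq:lower} and
Theorem~\ref{thm:main} give $k/2\le8\lambda^3\sqrt k$. Hence $\{s_1,\dots,s_k\}$ has the
required property once $k>256\lambda^6$.
\end{proof}

This applies, for instance, to every \cstar{}algebra between $A$ and
$(A\otimes A^\op)^{\otimes\infty}\otimes\mathcal O_2$. To get simple examples we use a
familiar inductive limit with point evaluations, as in~\cite{Dadarlat}.

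\begin{corollary}\label{cor:simple}
There is a simple, separable, unital \cstar{}algebra $D$ with an involutive
anti-automorphism such that the following hold for every nonzero exact
\cstar{}algebra~$E$.
\begin{enumerate}
\item For no twisted \'etale groupoid $(G,\Sigma)$ are $D\otimes E$ and
$C^*_\red(G,\Sigma)$ locally equivalent. In particular, they are never completely
isomorphic, Morita equivalent, or embeddable in each other.
\item $D\otimes E$ is not the closure of an increasing union of reduced \cstar{}algebras
of twisted \'etale groupoids.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\pi_m$ be the representation of $A$ on its first $m$ blocks, and let $q_m$ be its
dimension. Put $k_1=1$ and $k_{m+1}=k_m(1+q_m)$. Let $A_\infty$ be the inductive limit of
the unital embeddings
\[
M_{k_m}(A)\to M_{k_{m+1}}(A),\qquad
a\mapsto\operatorname{diag}\bigl(a,\ (\mathrm{id}\otimes\pi_m)(a)\otimes1_A\bigr).
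\]
A nonzero $a\in M_{k_m}(A)$ is a corner of each of its later images, and
$(\mathrm{id}\otimes\pi_l)(a)\ne0$ for large~$l$. For such $l$, the image of $a$ in
$M_{k_{l+1}}(A)$ has a nonzero scalar entry, so it generates $M_{k_{l+1}}(A)$ as an ideal.
Hence $A_\infty$ is simple. So is the minimal tensor product
$D\defeq A_\infty\otimes A_\infty^\op$, on which the flip defines an involutive
anti-automorphism. The algebra $D\otimes E$ is $1$-subordinate, and it contains the
completely isometric copy $A\otimes1\otimes e$ of $A$ for any $e\in E$ of norm one. Now
apply Corollary~\ref{cor:local}.
\end{proof}

\begin{remark}
By Renault's theorem~\cite{Renault}, $D\otimes E$ has no Cartan subalgebra when $E$ is
nonzero, separable and exact. If we only ask for an isomorphism, then $D$ has no twisted
model over any locally compact Hausdorff groupoid with Haar system, full or reduced.
Indeed, simplicity forces a full model to agree with the reduced one. By
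\cite[Theorem~A.1 and Remark~A.2]{BGP2}, if that algebra is unital then the groupoid is
\'etale, and the Haar system may be replaced by counting measures.
\end{remark}

\begin{remark}
For untwisted groupoids, local equivalence with $A$ can be excluded without the \'etale
hypothesis, and for full algebras too. When $C=M_N\otimes\overline A$, the sum over $t$ in
Theorem~\ref{thm:words} is empty. Comparing with~\eqref{eq:lower} as in the proof of
Corollary~\ref{cor:local}(1), we see that $A$ is not locally equivalent to $A^\op$. So it
is not locally equivalent to any self-opposite algebra. By the theorem of Buss and
Sims~\cite{Buss-Sims}, this rules out $C^*(G)$ and $C^*_\red(G)$ for every locally
compact, locally Hausdorff groupoid with Haar system. The same holds for the simple
algebra $A_\infty$, which is locally equivalent to~$A$. For twisted groupoids, we do not
know whether $A$ can be locally equivalent to a full algebra, or to the algebra of a
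groupoid that is not \'etale.
\end{remark}

\begin{remark}
Two features of our examples cannot be changed. First, they cannot be exact, since every
nonzero exact \cstar{}algebra is locally equivalent to~$\C$. Second, the subordination
hypothesis in Theorem~\ref{thm:main} is needed. Nishikawa~\cite{Nishikawa} proves that
every separable quasidiagonal \cstar{}algebra embeds in the reduced algebra of a Hausdorff
\'etale groupoid, and this applies to~$A$. Theorem~\ref{thm:main} says that any such
groupoid algebra has finite-dimensional subspaces that are arbitrarily far from all
subspaces of tensor words. Whether every separable \cstar{}algebra embeds in a reduced
\'etale groupoid algebra is a different question, which our methods do not settle.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BKNPW}
A.~S. Bandeira, D.~Kunisky, P.~Nizi\'c-Nikolac, L.~Pesenti and R.~Wang,
\emph{Matrix concentration and equivalent operators on Fock spaces}, arXiv:2610.01982.

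\bibitem{BC}
S.~Belinschi and M.~Capitaine, \emph{Strong convergence of tensor products of independent
G.U.E. matrices}, arXiv:2205.07695.

\bibitem{Brown-Ozawa}
N.~P. Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations},
Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{BGP1}
A.~Buss, L.~F. Garcia and T.~Pacheco, \emph{$B(H)$ is not a twisted groupoid
$C^*$-algebra}, arXiv:2603.21946.

\bibitem{BGP2}
A.~Buss, L.~F. Garcia and T.~Pacheco, \emph{Von Neumann algebras as reduced twisted
groupoid $C^*$-algebras}, arXiv:2609.10835.

\bibitem{Buss-Sims}
A.~Buss and A.~Sims, \emph{Opposite algebras of groupoid $C^*$-algebras},
arXiv:1708.04105.

\bibitem{CGV}
C.-F. Chen, J.~Garza-Vargas and R.~van Handel, \emph{A new approach to strong
convergence~II. The classical ensembles}, arXiv:2412.00593.

\bibitem{Dadarlat}
M.~Dadarlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer. J. Math. \textbf{122}
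(2000), 581--597.

\bibitem{Donvil-Vaes}
M.~Donvil and S.~Vaes, \emph{$W^*$-superrigidity for cocycle twisted group von Neumann
algebras}, Invent. Math. \textbf{240} (2025).

\bibitem{HT}
U.~Haagerup and S.~Thorbj\o rnsen, \emph{A new application of random matrices:
$\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. (2) \textbf{162}
(2005), 711--775.

\bibitem{Janson}
S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge Tracts in Math. 129, Cambridge Univ.
Press, 1997.

\bibitem{Junge-Pisier}
M.~Junge and G.~Pisier, \emph{Bilinear forms on exact operator spaces and
$B(H)\otimes B(H)$}, Geom. Funct. Anal. \textbf{5} (1995), 329--363.

\bibitem{Li}
X.~Li, \emph{Every classifiable simple $C^*$-algebra has a Cartan subalgebra}, Invent.
Math. \textbf{219} (2020), 653--699.

\bibitem{Moradi}
M.~Moradi, \emph{A simple separable nuclear $C^*$-algebra not isomorphic to its opposite},
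arXiv:2612.37334.

\bibitem{Nishikawa}
H.~Nishikawa, \emph{Embeddings of matrix algebras into the universal Roe algebra},
arXiv:2610.05410.

\bibitem{Pisier:book}
G.~Pisier, \emph{Introduction to operator space theory}, London Math. Soc. Lecture Note
Ser. 294, Cambridge Univ. Press, 2003.

\bibitem{Pisier:subexp}
G.~Pisier, \emph{Random matrices and subexponential operator spaces}, Israel J. Math.
\textbf{203} (2014), 223--273.

\bibitem{Renault}
J.~Renault, \emph{Cartan subalgebras in $C^*$-algebras}, Irish Math. Soc. Bull.
\textbf{61} (2008), 29--63.

\bibitem{Shlyakhtenko}
D.~Shlyakhtenko, \emph{Failure of strong convergence of matrices with fermionic entries},
arXiv:2606.28648.

\end{thebibliography}

\end{document}
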